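\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\def\Br{\mathrm{Br}} \def\End{\mathrm{End}} \def\Ext{\mathrm{Ext}}
\def\cx{\mathrm{cx}} \def\ann{\mathrm{ann}} \def\soc{\mathrm{soc}}
\def\Rey{\mathrm{Rey}} \def\tr{\mathrm{tr}} \def\ten{\otimes}
\def\HHbar{\overline{HH}{}^*} \def\CE{\mathcal{E}}
\def\fn{\mathfrak{n}} \def\fp{\mathfrak{p}}

\title[Stable equivalences and abelian defect groups]
{Stable equivalences preserve the local structure of blocks with abelian defect groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
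Let $B$, $B'$ be blocks of finite group algebras over an algebraically closed
field of prime characteristic which are stably equivalent of Morita type. We
show that if $B$ has a non-trivial abelian defect group, then $B$ and $B'$ have
isomorphic defect groups, isomorphic fusion systems and the same
K\"ulshammer--Puig class, so that their Brauer correspondents have isomorphic
source algebras. Nothing is assumed about the vertices and sources of the
bimodules, or about the defect groups of $B'$, and the classification of finite
simple groups is not used. In particular $B$ and $B'$ have the same number of
weights. Combined with the recently announced proof of Alperin's weight
conjecture, this yields the Auslander--Reiten conjecture for such equivalences.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of prime characteristic $p$.
Alperin's weight conjecture \cite{Alp} predicts that the number $\ell(B)$ of
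isomorphism classes of simple modules of a block $B$ equals a locally defined
number $w(B)$, the number of classes of $B$-weights. A conjecture of Auslander
and Reiten predicts that stable equivalences preserve the number of isomorphism
classes of non-projective simple modules.

Kessar and Linckelmann bring the two conjectures together in \cite[\S 6]{KL}.
They consider a stable equivalence of Morita type between a block and its
Brauer correspondent, and obtain equal numbers of simple modules provided that
a certain endomorphism algebra is self-injective. To pass to weights in general
they require the equivalence to be splendid, and they point out the reason: an
arbitrary stable equivalence of Morita type is not known to preserve fusion.
This is an instance of a basic question of block theory, namely how much of
the local structure of a block is determined by its module category, its
derived category, or its stable category. We answer this question for blocks
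with abelian defect groups.

\medskip
Let $B$ be a block with defect group $P$ and inertial quotient $E$. The source
algebras of the Brauer correspondent of $B$ are twisted group algebras
$k_\alpha(P\rtimes E)$, where $\alpha\in H^2(E,k^\times)$ is the
K\"ulshammer--Puig class. We call $(P,E,\alpha)$ the {\em local triple} of $B$.
An isomorphism of local triples is a pair of group isomorphisms $P\cong P'$ and
$E\cong E'$ which is compatible with the actions and sends $\alpha$ to
$\alpha'$. If $P$ is abelian, then the fusion system of $B$ is that of
$P\rtimes E$, and $w(B)=\ell(k_\alpha E)$.

\begin{Theorem} \label{main-thm}
Let $G$, $G'$ be finite groups, $B$ a block of $kG$ with a non-trivial abelian
defect group, and $B'$ any block of $kG'$. Suppose that there is a stable
equivalence of Morita type between $B$ and $B'$. Then the local triples of $B$
and $B'$ are isomorphic. In particular, $B$ and $B'$ have isomorphic defect
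groups and fusion systems, and their Brauer correspondents have isomorphic
source algebras.
\end{Theorem}

The proof is completed in Section \ref{alpha-section}. Morita equivalences and
derived equivalences induce stable equivalences of Morita type, so the Theorem
applies to these as well. To the best of our knowledge it is new already for
Morita equivalences.

The closest earlier results are the following. Puig \cite{Puig} showed that the
local structure is preserved by equivalences given by bimodules with
endopermutation sources, and that nilpotent blocks are preserved by stable
equivalences of Morita type over a $p$-adic ring. Bessenrodt \cite{Bes}
recovered the isomorphism type of a defect group which is known to be abelian
from the modules of the block. Over a $p$-adic ring, Morita and derived
equivalences preserve the property of having abelian defect groups, by Brauer's
height zero conjecture \cite{KM}, \cite{MNST}; this uses ordinary characters
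and the classification of finite simple groups. Some hypothesis on the defect
groups is necessary, since there are non-isomorphic $2$-groups with isomorphic
group algebras in characteristic $2$, by \cite{GMR}.

\begin{Corollary} \label{AR-cor}
With the hypotheses of Theorem \ref{main-thm}, the following hold.
\begin{itemize}
\item[{\rm (i)}] We have $w(B)=w(B')$. Thus if Alperin's weight conjecture
holds for $B$ and $B'$, then $\ell(B)=\ell(B')$.
\item[{\rm (ii)}] If Brou\'e's abelian defect group conjecture holds for $B$
and $B'$, then $B$ and $B'$ are derived equivalent.
\end{itemize}
\end{Corollary}

The main result of the recent preprint \cite{OAI} is that $\ell(B)=w(B)$ for
every block of every finite group. Granting that result, statement (i) proves
the Auslander--Reiten conjecture for all stable equivalences of Morita type
between two blocks one of which has abelian defect groups. Nothing else in this
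paper depends on \cite{OAI}.

\medskip
Theorem \ref{main-thm} is the combination of two results. The first recognises
abelian defect groups.

\begin{Theorem} \label{abelian-thm}
With the hypotheses of Theorem \ref{main-thm}, the defect groups of $B'$ are
abelian.
\end{Theorem}

This is proved in Section \ref{abelian-section}. The second result concerns a
weaker notion of equivalence, in which projective bimodules are replaced by
bimodules of less than maximal complexity. The terminology is reviewed in
Section \ref{background-section}.

\begin{Definition} \label{generic-Def}
Let $A$, $A'$ be blocks whose defect groups have the same rank $r\geq 1$. A
perfect $A$-$A'$-bimodule $X$ is called a {\em generic equivalence} if the
adjunction units $A'\to X^*\ten_A X$ and $A\to X\ten_{A'}X^*$ are split
injective, with cokernels of complexity less than $r$.
\end{Definition}

\begin{Theorem} \label{generic-thm}
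Two blocks with non-trivial abelian defect groups are generically equivalent if
and only if their local triples are isomorphic.
\end{Theorem}

This is proved in Section \ref{alpha-section}. The idea is as follows. A
generic equivalence preserves the quotient of Hochschild cohomology by its
largest ideal of smaller dimension. In the abelian case this quotient is the
ring $(kP\ten_k H^*(P,k))^E$. Modulo its nilradical it is the ring of
invariants of $E$ on a polynomial ring, which does not determine $E$ if $E$
contains reflections. The nilradical, however, records the orders of the
reflections, and purity of the branch locus then recovers $E$. The class
$\alpha$ is detected on a generic cyclic shifted subgroup of $P$.

Discarding modules of non-maximal complexity goes back to Carlson, Donovan and
Wheeler \cite{CDW}, and Proposition \ref{Green-Prop} is a bimodule analogue of
their results and those of Benson \cite{Ben95}. The variety of the Hochschild
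cohomology of an arbitrary block was determined by Linckelmann \cite{Li10}. The
use of traces in Section \ref{alpha-section} is in the spirit of Benson and
Carlson \cite{BC}, and generic Jordan types are studied in \cite{FPS}.

\section{Background on blocks, complexity and Hochschild cohomology}
\label{background-section}

We refer to \cite{LiBook} for block theory and to \cite[Chapters 4, 5]{Ben} for
cohomology, complexity and rank varieties. Modules over blocks are finitely
generated, and unadorned tensor products are over $k$. The {\em rank} of a
$p$-group is the largest rank of an elementary abelian subgroup.

Let $A$, $A'$ be blocks. An $A$-$A'$-bimodule $X$ is {\em perfect} if it is
projective on either side. In that case the functors given by $X$ and its
$k$-dual $X^*$ are biadjoint. The unit $\eta:A'\to X^*\ten_AX$ of one
adjunction is dual to the counit $\epsilon:X^*\ten_AX\to A'$ of the other. The
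{\em transfer} $Z(A)\to Z(A')$ sends $z$ to
$\epsilon\circ(1\ten z)\circ\eta$, where $z$ acts on $X$ by left
multiplication.

The {\em Reynolds ideal} of $A$ is $\Rey(A)=Z(A)\cap\soc(A)$. A symmetrising
form identifies $Z(A)$ with the space of symmetric linear forms on $A$, and
$\Rey(A)$ with the span of the $k$-valued characters of $A$-modules. The
transfer sends the character of $U$ to the character of $X^*\ten_AU$, and hence
sends $\Rey(A)$ into $\Rey(A')$; see \cite{KLZ} for more on these maps. The sum
of all $p$-elements of a finite group $G$ lies in $Z(kG)\cap\soc(kG)$, since by
a theorem of Reynolds this space is spanned by the $p'$-section sums.

For a non-negatively graded vector space $M$ we denote by $\gamma(M)$ the least
integer $d\geq 0$ such that $\dim_k(M^n)=O(n^{d-1})$. For a finitely generated
graded module over a finitely generated graded-commutative algebra, this is the
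Krull dimension. The {\em complexity} $\cx(U)$ of a module or bimodule $U$ is
the value of $\gamma$ on a minimal projective resolution. We use the following
standard facts.

\begin{Lemma} \label{cx-Lemma}
Let $G$ be a finite group, $P$ a finite $p$-group, and $U$, $U'$ two
$kG$-modules.
\begin{itemize}
\item[{\rm (i)}] The complexity of an indecomposable $p$-permutation module is
the rank of its vertices. In particular, the complexity of a block as a
bimodule is the rank of its defect groups.
\item[{\rm (ii)}] The $H^*(G,k)$-module $\Ext^*_{kG}(U,U')$ is finitely
generated, of dimension at most $\cx(U')$. If $G=P$, then
$\cx(U)=\gamma(H^*(P,U))$.
\item[{\rm (iii)}] If $G=P$ and $\dim_k(U)$ is prime to $p$, then $\cx(U)$ is
the rank of $P$.
\item[{\rm (iv)}] The tensor product of a perfect bimodule $Z$ over blocks with
a module, or with a perfect bimodule on either side, has complexity at most
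$\cx(Z)$.
\end{itemize}
\end{Lemma}

Once a rank $r$ is fixed, we call a graded space $M$ {\em small} if
$\gamma(M)<r$. Let $\CE$ be a graded algebra which is finitely generated as a
module over a finitely generated graded-central subalgebra $H$. The largest
small graded $H$-submodule $t(\CE)$ of $\CE$ is an ideal. It is therefore the
largest small graded ideal of $\CE$, and does not depend on $H$. We set
$$\overline{\CE}=\CE/t(\CE).$$
This applies to the Hochschild cohomology $HH^*(A)$ of a block $A$, in which
case we write $\HHbar(A)$. It also applies to $\Ext^*_A(U,U)$, with $H$ the
image of $HH^*(A)$.

\section{On generic equivalences} \label{generic-section}

\begin{Lemma} \label{generic-Lemma}
Duals and tensor products of generic equivalences are generic equivalences. If
two blocks $B$, $B'$ are stably equivalent of Morita type and $B$ has a
non-trivial defect group, then $B$ and $B'$ are generically equivalent, and
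their defect groups have the same order.
\end{Lemma}

\begin{proof}
Definition \ref{generic-Def} is symmetric in $X$ and $X^*$. The unit for a
tensor product is composed from the units for the factors, so the first
statement follows from Lemma \ref{cx-Lemma} (iv).

The order of a defect group is the largest elementary divisor of the Cartan
matrix, which is the exponent of the Grothendieck group of the stable category.
Hence it is the same for $B$ and $B'$. We may assume that the stable
equivalence is given by a bimodule $M$ and its dual
\cite[Proposition 2.17.5]{LiBook}. As $B$ is a summand of
$M\ten_{B'}B'\ten_{B'}M^*$, and vice versa, the ranks of the defect groups
agree by Lemma \ref{cx-Lemma}. The units are isomorphisms in the stable
categories of perfect bimodules. Since $B$ and $B'$ are indecomposable
non-projective bimodules, the units are split injective with projective
cokernels.
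\end{proof}

\begin{Proposition} \label{invariants-Prop}
Let the $A$-$A'$-bimodule $X$ be a generic equivalence.
\begin{itemize}
\item[{\rm (i)}] The bimodule $X$ induces an isomorphism of graded algebras
$\theta:\HHbar(A)\to\HHbar(A')$.
\item[{\rm (ii)}] The isomorphism $\theta$ sends the image of $\Rey(A)$ onto
the image of $\Rey(A')$.
\item[{\rm (iii)}] Let $T$ be an $A'$-module and $U=X\ten_{A'}T$. Then $X$
induces an isomorphism of graded algebras
$\overline{\Ext^*_{A'}(T,T)}\cong\overline{\Ext^*_A(U,U)}$, compatible through
$\theta$ with the actions of Hochschild cohomology.
\end{itemize}
\end{Proposition}

\begin{proof}
Write $X^*\ten_AX=\eta(A')\oplus Z'$, with $\cx(Z')<r$. Let
$\CE=\Ext^*(X,X)$, taken in the category of $A$-$A'$-bimodules. Tensoring with
$X$ gives algebra homomorphisms from $HH^*(A)$ and $HH^*(A')$ to the graded
centre of $\CE$. By adjunction,
$$\CE\cong \Ext^*(A',X^*\ten_AX)=HH^*(A')\oplus\Ext^*(A',Z')$$
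as $HH^*(A')$-modules, and the second summand is small. Thus
$\HHbar(A')\to\overline\CE$ is an isomorphism. By symmetry so is
$\HHbar(A)\to\overline\CE$. This defines $\theta$ and proves (i).

The counit $\epsilon$ is split surjective, being dual to $\eta$. The bimodule
$A'$ is indecomposable, and it is not a summand of $Z'$ because $\cx(A')=r$.
Hence $\epsilon\circ\eta$ is invertible in $Z(A')$, and we may take
$Z'=\ker(\epsilon)$. With this choice, the displayed decomposition shows that
$\theta$ sends the image of $z\in Z(A)$ to the image of
$(\epsilon\circ\eta)^{-1}$ times the transfer of $z$. So the image of
$\Rey(A)$ is mapped into that of $\Rey(A')$, and (ii) follows by symmetry.

For (iii), the actions of both Hochschild cohomology algebras on
$\Ext^*_A(U,U)$ factor through the homomorphism $\CE\to\Ext^*_A(U,U)$ induced
by $-\ten_{A'}T$. This map is $HH^*(A)$-linear, so it sends $t(\CE)$ into
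$t(\Ext^*_A(U,U))$. Hence the two actions on $\overline{\Ext^*_A(U,U)}$
correspond through $\theta$. By adjunction,
$$\Ext^*_A(U,U)\cong\Ext^*_{A'}(T,T)\oplus\Ext^*_{A'}(T,Z'\ten_{A'}T)$$
as right $HH^*(A')$-modules, where the first summand is embedded by the algebra
homomorphism induced by $X\ten_{A'}-$. The second summand and
$t(\Ext^*_{A'}(T,T))$ are small submodules, so they map to zero in
$\overline{\Ext^*_A(U,U)}$. Conversely, $t(\Ext^*_A(U,U))$ meets the first
summand in a small ideal. This proves (iii).
\end{proof}

If $(P,E,\alpha)$ is a local triple with $P$ abelian, then
$k_\alpha(P\rtimes E)$ is a block of $P\rtimes\hat E$ with defect group $P$,
for some finite central $p'$-extension $\hat E$ of $E$.

\begin{Proposition} \label{Green-Prop}
Let $B$ be a block of $kG$ with local triple $(P,E,\alpha)$, where $P$ is
non-trivial and abelian. Then $B$ is generically equivalent to
$k_\alpha(P\rtimes E)$.
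\end{Proposition}

\begin{proof}
Let $b=1_B$, let $r$ be the rank of $P$, and set $Y=\Omega_1(P)$. Choose
$B$-Brauer pairs $(Y,e)\leq(P,e_P)$ and set $N=N_G(Y,e)$. Since $N_G(P,e_P)$
controls fusion, we have $N=C_G(Y)N_G(P,e_P)$, so $N/C_G(Y)$ is a $p'$-group.
The algebra $D=kNe$ is a block of $kN$ with maximal Brauer pair $(P,e_P)$ and
the same local triple as $B$.

The $p'$-group $E$ acts faithfully on $Y$. Thus the block $kC_G(Y)e$ has an
abelian defect group and trivial inertial quotient, so it is nilpotent. A block
which covers a nilpotent block of a normal subgroup of index prime to $p$ is
Morita equivalent to its Brauer correspondent. This follows from \cite{KP}, and
is a special case of the main theorem of \cite{Zhou}. Hence $D$ is Morita
equivalent to $k_\alpha(P\rtimes E)$, and it suffices to show that the
$B$-$D$-bimodule $X=Be$ is a generic equivalence.

The unit $D\to X^*\ten_BX\cong eBe$ is multiplication by $b$. Its composition
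with the map $eBe\to D$ induced by the canonical projection $kG\to kN$ is
multiplication by an element $z\in Z(D)$ with $\Br_Y(z)=e$. As $Z(D)$ is local,
$z$ is invertible. So the unit is split injective; let $Z'$ be its cokernel.

The vertices of the indecomposable summands of the $p$-permutation
$k(N\times N)$-module $Z'$ are conjugate to twisted diagonal subgroups of
$P\times P$. Any such subgroup of rank $r$ contains
$\Delta=\{(y,\varphi(y))\mid y\in Y\}$ for some automorphism $\varphi$ of $Y$.
The elements of $G$ fixed by $\Delta$ lie in $N_G(Y)$, and $ege=0$ for
$g\in N_G(Y)\setminus N$. Since $\Br_Y(b)e=e$, the Brauer constructions
$(eBe)(\Delta)$ and $D(\Delta)$ have the same dimension. Thus $Z'(\Delta)=0$,
and it follows that $\cx(Z')<r$.

Since $\Br_P(be)\neq0$, there is a source idempotent $i\in B^P$ such that $Bi$
is a summand of $X$ as a $B$-$kP$-bimodule. Now $B$ is a summand of
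$Bi\ten_{kP}iB$, hence of $X\ten_D(D\ten_{kP}iB)$. Therefore the counit
$X\ten_DX^*\to B$ is split surjective, and the unit $B\to X\ten_DX^*$ is split
injective. Let $Z$ be its cokernel. Decomposing $X\ten_DX^*\ten_BX$ in two ways
and cancelling $X$ gives $Z\ten_BX\cong X\ten_DZ'$. As $Z$ is a summand of
$Z\ten_BX\ten_DX^*$, we get $\cx(Z)\leq\cx(Z')<r$.
\end{proof}

\section{Blocks with a normal abelian defect group} \label{normal-section}

Let $C=k_\alpha(P\rtimes E)$, where $P$ is abelian of rank $r\geq1$ and $E$ is
a $p'$-group acting faithfully on $P$. The notation of this section is kept for
the rest of the paper.

Write $P=\prod_aP_a$, with $P_a$ an $E$-stable subgroup which is homocyclic of
exponent $p^a$ or trivial. Let $W_a$ be an $E$-stable complement of $J(kP_a)^2$
in $J(kP_a)$, and set $W=\bigoplus_aW_a$. Then
$W_a\cong k\ten_{\mathbb F_p}P_a/\Phi(P_a)$ as $kE$-modules. Let
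$x_1,\dots,x_r$ be any basis of $W$ made up of bases of the $W_a$, and set
$q_i=p^a$ if $x_i\in W_a$. Then
$$kP=k[x_1,\dots,x_r]/(x_1^{q_1},\dots,x_r^{q_r}).$$
The socle of $kP$ is spanned by the $E$-fixed element $\sigma=\sum_{y\in P}y$,
which is a scalar multiple of $\prod_ix_i^{q_i-1}$.

We give $kP$ the cocommutative Hopf algebra structure for which the elements of
$W$ are primitive. This structure is preserved by $E$. The algebra
$H^*(P)=\Ext^*_{kP}(k,k)$ does not depend on this choice, and it has an
$E$-stable decomposition
$$H^*(P)=\Lambda(V)\ten S.$$
Here $V$ is the space of elements of $H^1(P)$ with square zero, and $S$ is a
polynomial algebra on an $E$-stable graded subspace which is isomorphic to
$W^*$ as a $kE$-module. If $p$ is odd, then $V\cong W^*$ and the generators of
$S$ have degree $2$. If $p=2$, they have degree $1$ or $2$. We set
$$R=S^E,\qquad \Gamma=kP\ten\Lambda(V),\qquad H=(\Gamma\ten S)^E,$$
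and we denote by $K$ the field of fractions of $S$. This is a Galois extension
of the field of fractions of $R$, with group $E$. By Galois descent, for any
$S$-module $M$ with a semilinear action of $E$ we have
\begin{equation} \label{descent}
K\ten_RM^E\cong K\ten_SM.
\end{equation}
The nilradical of $H$ is $\fn=(J(\Gamma)\ten S)^E$, and $H/\fn=R$.

\begin{Lemma} \label{H-Lemma}
We have $\HHbar(C)\cong H$ as graded algebras. The image of $\Rey(C)$ in $H$ is
contained in $k\sigma$.
\end{Lemma}

\begin{proof}
Write $C=\bigoplus_{s\in E}kP\hat s$. Since $E$ is a $p'$-group,
$$HH^*(C)=\Big(\bigoplus_{s\in E}HH^*(kP,kP\hat s)\Big)^E.$$
Under conjugation by $P$, the space $kP\hat s$ is a permutation module with
point stabilisers $C_P(s)$. If $s\neq1$, then $C_P(s)$ is a proper direct
factor of $P$, so the corresponding summand is small. As $kP$ is a commutative
Hopf algebra, the summand for $s=1$ is $HH^*(kP)=kP\ten H^*(P)$. Its fixed
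points form the subalgebra $H$, which is torsion free over $R$ and so has no
nonzero small $R$-submodule. This proves the first statement. The second holds
because $\soc(C)=\sigma C$.
\end{proof}

We use the chosen Hopf algebra structure for the identification
$HH^*(kP)=kP\ten H^*(P)$. Then, for any $C$-module $U$, the subalgebra $R$ of
$HH^*(C)$ acts on $\Ext^*_C(U,U)=\Ext^*_{kP}(U,U)^E$ through the tensor product
of $kP$-modules.

\section{Recognising abelian defect groups, and proof of Theorem
\ref{abelian-thm}} \label{abelian-section}

\begin{Lemma} \label{Brauer-Lemma}
Let $A$ be a block of $kG$ whose defect groups have rank $r\geq 1$. There are
an abelian subgroup $Q$ of a defect group of $A$, a polynomial algebra $S_Q$ in
$r$ variables, and an algebra homomorphism
$$\varphi:\HHbar(A)\to S_Q\ten kQ$$
with the following properties.
\begin{itemize}
\item[{\rm (i)}] The algebra $S_Q$ is finite over the image of the composition
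of $\varphi$ with the augmentation $S_Q\ten kQ\to S_Q$.
\item[{\rm (ii)}] The map $\varphi$ is nonzero on the image of $\Rey(A)$.
\end{itemize}
\end{Lemma}

\begin{proof}
Among the $A$-Brauer pairs $(Q,e)$ with $Q$ abelian of rank $r$, choose one
with $|Q|$ maximal. Set $N=C_G(Q)$. If $y$ lies in a defect group of $kNe$,
then the abelian group $Q\langle y\rangle$ is the first component of an
$A$-Brauer pair, so $y\in Q$. Thus $kNe$ has the central defect group $Q$. It
is therefore a matrix algebra over $kQ$, and $Z(kNe)\cong kQ$.

Let $S_Q$ be the quotient of $H^*(Q,k)$ by its nilradical. Let $Q$ act on $kG$
by conjugation. The images of the transfers from the proper subgroups of $Q$
span ideals $I$ of $H^*(Q,kG)$ and $I_0$ of $H^*(Q,k)$. As $Q$ has no fixed
point in $G\setminus N$, the inclusion $kN\subseteq kG$ induces an algebra
isomorphism
$$(H^*(Q,k)/I_0)\ten kN\cong H^*(Q,kG)/I.$$
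The transfer from a proper subgroup to an elementary abelian $p$-group is zero
on cohomology with coefficients in $k$. By the Mackey formula, $I_0$ restricts
to zero on $\Omega_1(Q)$, so $I_0$ consists of nilpotent elements. Restriction
to $Q$ therefore yields an algebra homomorphism
$$HH^*(kG)=H^*(G,kG)\to S_Q\ten kN,$$
which is $\Br_Q$ in degree zero. Its image is fixed by $N$, so lies in
$S_Q\ten Z(kN)$. Multiplying by $e$, we obtain an algebra homomorphism
$\varphi:HH^*(A)\to S_Q\ten kQ$.

On $H^*(G,k)$ the map $\varphi$ is induced by restriction to $Q$, and $S_Q$ is
finite over $H^*(G,k)$. This gives (i). It also shows that the free
$S_Q$-module $S_Q\ten kQ$ has no nonzero small $H^*(G,k)$-submodule, so that
$\varphi$ factors through $\HHbar(A)$.

Let $z$ be the product of $1_A$ and the sum of all $p$-elements of $G$. Then
$z\in\Rey(A)$, and $\varphi(z)=ec$, where $c$ is the sum of all $p$-elements of
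$N$. Multiplication by the sum of the elements of $Q$ induces an injective map
$k(N/Q)\to kN$. It sends $\bar ec_1$ to $ec$, where $\bar e$ is the image of
$e$ and $c_1$ is the sum of all $p$-elements of $N/Q$. The block $\bar e$ has
defect zero, so its ordinary character vanishes on the non-trivial
$p$-elements. Its central character thus takes the value $1$ on $c_1$. Hence
$\bar ec_1\neq0$, and so $ec\neq0$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{abelian-thm}]
Let $(P,E,\alpha)$ be the local triple of $B$, and let $P'$ be a defect group
of $B'$. By Lemma \ref{generic-Lemma} and Proposition \ref{Green-Prop}, we have
$|P|=|P'|$, and $B'$ is generically equivalent to $C=k_\alpha(P\rtimes E)$. By
Proposition \ref{invariants-Prop} and Lemma \ref{H-Lemma}, we may identify
$\HHbar(B')$ with $H$ in such a way that the image of $\Rey(B')$ lies in
$k\sigma$. Lemma \ref{Brauer-Lemma} yields an abelian subgroup $Q$ of $P'$ and
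an algebra homomorphism
$$\varphi:H\to K_Q\ten kQ$$
with $\varphi(\sigma)\neq0$, where $K_Q$ is the field of fractions of $S_Q$.

By Lemma \ref{Brauer-Lemma} (i), the image of $H$ in the residue field $K_Q$ of
the local ring $K_Q\ten kQ$ has Krull dimension $r$. It is a quotient of the
$r$-dimensional domain $R$, so it is isomorphic to $R$. Thus $\varphi(f)$ is
invertible for every nonzero $f\in R$.

By (\ref{descent}), each $W_a\ten K$ has a $K$-basis contained in
$(W_a\ten S)^E$. Let $y_1,\dots,y_r\in H$ be the union of these bases, numbered
like the $x_i$. Then $y_i^{q_i}=0$, and $\prod_iy_i^{q_i-1}$ spans the socle of
$kP\ten K$. This product is therefore equal to $f\sigma$ for some nonzero
$f\in R$. Consider the $K_Q$-algebra homomorphism
$$K_Q[X_1,\dots,X_r]/(X_1^{q_1},\dots,X_r^{q_r})\to K_Q\ten kQ,
\qquad X_i\mapsto\varphi(y_i).$$
It sends the generator $\prod_iX_i^{q_i-1}$ of the socle to
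$\varphi(f)\varphi(\sigma)\neq0$, so it is injective. Comparing dimensions
gives $|P|\leq|Q|\leq|P'|=|P|$. Hence $P'=Q$ is abelian.
\end{proof}

\section{Reflections and the inertial quotient} \label{inertial-section}

We show in this section that the graded algebra $H$ determines $P$, $E$ and the
action of $E$ on $P$.

Grade $\Gamma=kP\ten\Lambda(V)$ by word length, so that $\Gamma_1=W\oplus V$.
The top component $\Gamma_n$ is the socle of $\Gamma$ and has dimension $1$. By
(\ref{descent}), the ideal $\fn$ spans $J(\Gamma)\ten K$ over $K$. Hence $n$ is
the largest integer with $\fn^n\neq0$, and
$$\ann_H(\fn)=(\Gamma_n\ten S)^E,\qquad
\fn^n=\big((\Gamma_1\ten S)^E\big)^n.$$
Both are modules over $H/\fn=R$. For a prime ideal $\fp$ of height one in $R$,
we denote by $\lambda(\fp)$ the length of the localisation of
$\ann_H(\fn)/\fn^n$ at $\fp$. This number depends only on the ring $H$ and the
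prime $\fp$.

Let $I\leq E$ be the inertia group of a prime of $S$ over $\fp$. It is cyclic,
its order $e(\fp)$ is the ramification index of $S$ over $\fp$, and its
non-trivial elements are reflections, that is, they fix a hyperplane of $W$
pointwise. Every reflection in $E$ lies in such an inertia group. The module
$W$ is defined over $\mathbb F_p$, so the non-trivial eigenvalue of a
reflection lies in $\mathbb F_p$. Hence $e(\fp)$ divides $p-1$. If
$e(\fp)>1$, then $[P,I]$ is a cyclic direct factor of $P$, and we denote its
order by $q(\fp)$.

\begin{Lemma} \label{lambda-Lemma}
If $e(\fp)=1$, then $\lambda(\fp)=0$. If $e(\fp)>1$, then
$$\lambda(\fp)=\frac{q(\fp)-1}{e(\fp)}.$$
In particular, $\lambda(\fp)$ determines $e(\fp)$, and it determines $q(\fp)$
if $e(\fp)>1$.
\end{Lemma}

\begin{proof}
Let $\tilde R$ be the strict henselisation of $R_\fp$, and $\tilde S$ that of
$S$ at the chosen prime over $\fp$. These are discrete valuation rings, we have
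$\tilde S^I=\tilde R$, and $\tilde R\ten_RS$ is induced from $\tilde S$ along
$I\leq E$. Thus
$$\tilde R\ten_R(M\ten S)^E\cong(M\ten\tilde S)^I$$
for every $kE$-module $M$, compatibly with products. Base change to $\tilde R$
preserves lengths, so we may compute $\lambda(\fp)$ with $\tilde S$ and $I$ in
place of $S$ and $E$. If $I=1$, then $\lambda(\fp)=0$ because
$\Gamma_1^n=\Gamma_n$.

Suppose that $e=e(\fp)>1$, so that $p$ is odd, and set $q=q(\fp)$. Choose the
basis $x_i$ of $W$, and a basis $v_i$ of $V\cong W^*$, such that a generator of
$I$ multiplies $x_1$ by a primitive $e$-th root of unity $\zeta$, multiplies
$v_1$ by $\zeta^{-1}$, and fixes the other basis elements. Then $q_1=q$. The
prime of $S$ is generated by an element $\xi$ of degree $2$ with eigenvalue
$\zeta^{-1}$, and $\xi^e$ is a uniformiser of $\tilde R$.

The $\tilde R$-module $(\Gamma_1\ten\tilde S)^I$ has the basis
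$$x_1\xi,\quad v_1\xi^{e-1},\quad x_i,\ v_i\quad(2\leq i\leq r).$$
Its $n$-th power is therefore generated by $\tau\xi^{(q-1)+(e-1)}$, where
$\tau=\prod_ix_i^{q_i-1}\prod_iv_i$. Since $e$ divides $q-1$, the element
$\tau$ has eigenvalue $\zeta^{-1}$. So $(\Gamma_n\ten\tilde S)^I$ is generated
by $\tau\xi^{e-1}$, and $\lambda(\fp)=(q-1)/e$.

Finally, if $q=p^a$, then the expansion of $(q-1)/e$ in base $p$ has exactly
$a$ digits, all equal to $(p-1)/e$. This proves the last statement.
\end{proof}

Let now $C'=k_{\alpha'}(P'\rtimes E')$ be a second algebra as in Section
\ref{normal-section}. We use primes for the objects associated with $C'$.

\begin{Proposition} \label{PE-Prop}
Let $\theta:H\to H'$ be an isomorphism of graded algebras.
\begin{itemize}
\item[{\rm (i)}] The induced isomorphism $R\cong R'$ extends to an isomorphism
of graded algebras $S\cong S'$, which identifies $E$ with $E'$.
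\item[{\rm (ii)}] With this identification, there is an $E$-equivariant group
isomorphism $P\cong P'$.
\end{itemize}
\end{Proposition}

\begin{proof}
Identify $R$ with $R'$. By Lemma \ref{lambda-Lemma}, the extensions $S$ and
$S'$ have the same ramification index over every height one prime of $R$. Both
are tamely ramified, since $E$ and $E'$ are $p'$-groups. Let $Z$ be the
normalisation of the quotient of $S\ten_RS'$ by a minimal prime lying over the
zero ideal of $R$. Then $Z$ is a non-negatively graded normal domain with
$Z_0=k$. It is finite over $S$ and over $S'$, and its field of fractions is a
compositum of $K$ and $K'$.

By Abhyankar's lemma, $Z$ is unramified over $S$ at all primes of height one.
By purity of the branch locus, which applies to finite normal extensions of a
regular ring, $Z$ is \'etale over $S$; see \cite[Exp.~X, \S 3]{SGA} for both
results. Let $S_+$ be the ideal of elements of positive degree in $S$. Then
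$Z/S_+Z$ is a local \'etale $k$-algebra, hence equal to $k$. The graded
Nakayama lemma gives $Z=S$, and by symmetry $Z=S'$. Both $E$ and $E'$ are now
the Galois group of $K$ over the field of fractions of $R$. This proves (i).

For (ii), identify $S=S'$ and $E=E'$. It suffices to show that $W_a\cong W'_a$
as $kE$-modules for all $a$. Indeed, $P_a/\Phi(P_a)$ and $P'_a/\Phi(P'_a)$ are
then isomorphic $\mathbb F_pE$-modules, and $P_a$, $P'_a$ are their projective
covers over $(\mathbb Z/p^a)E$.

The ideal $\fn_2=(\Gamma_{\geq2}\ten S)^E$ consists of those $y\in\fn$ for
which $fy\in\fn^2$ for some $f\in H\setminus\fn$, so it is preserved by
$\theta$. Let $M_a$ be the subspace of $\fn/\fn_2=(\Gamma_1\ten S)^E$ spanned
by the images of the homogeneous elements $y\in\fn$ with $y^{p^a}=0$. Setting
$W_{\leq a}=\bigoplus_{c\leq a}W_c$, we claim that for $a\geq1$ we have
$$M_a=((W_{\leq a}\oplus V)\ten S)^E.$$
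The elements of $W_{\leq a}\ten S$ and of $V\ten S$ have $p^a$-th power zero,
which gives one inclusion. For the other, let $y^{p^a}=0$, and write the image
of $y$ in the commutative ring $kP\ten S$ as an $S$-linear combination of
monomials in the $x_i$. Taking $p^a$-th powers term by term shows that the
coefficient of $x_i$ vanishes whenever $q_i>p^a$. The claim follows. Thus
$\theta$ induces an isomorphism of graded $R$-modules
\begin{equation} \label{covariants}
((W_{\leq a}\oplus V)\ten S)^E\cong((W'_{\leq a}\oplus V')\ten S)^E,
\end{equation}
where $W$, $W'$ are in degree $0$ and $V$, $V'$ are in degree $1$.

Let $E_0$ be the normal subgroup of $E$ generated by the reflections. Write any
$kE$-module as $M=M^\circ\oplus M^\bullet$, where $M^\circ$ is the submodule of
$E_0$-fixed points and $M^\bullet$ is its unique complement. We show next that
$W_a^\bullet\cong (W'_a)^\bullet$ and $V^\bullet\cong (V')^\bullet$. This is
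clear if $E_0=1$. Otherwise $p$ is odd, and $W^*$, $(W')^*$, $V$, $V'$ are all
isomorphic to the degree $2$ part of $S$. A reflection acts non-trivially on
exactly one composition factor of $W$. If the reflection lies in an inertia
group over $\fp$, then this factor belongs to $W_a$, where $p^a=q(\fp)$. The
same holds for $W'$, with the same number $q(\fp)$, by Lemma
\ref{lambda-Lemma}. This gives the required isomorphisms.

By the Krull--Schmidt theorem for graded $R$-modules, we may cancel the
corresponding summands in (\ref{covariants}). We obtain
$(M\ten S)^E\cong(M'\ten S)^E$, where $M=(W_{\leq a}\oplus V)^\circ$ and
$M'=(W'_{\leq a}\oplus V')^\circ$. All inertia groups of height one primes act
trivially on $M$. By the first paragraph of the proof of Lemma
\ref{lambda-Lemma}, the natural map
$$S\ten_R(M\ten S)^E\to M\ten S$$
is an isomorphism at all primes of height at most one. Hence the free
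$S$-module $M\ten S$, with its grading and its action of $E$, is the double
$S$-dual of the left side. The same holds for $M'$. So there is a graded
$E$-equivariant isomorphism of $S$-modules $M\ten S\cong M'\ten S$. In degree
zero this reads $W_{\leq a}^\circ\cong(W'_{\leq a})^\circ$. As this holds for
all $a$, we get $W_a\cong W'_a$ for all $a$.
\end{proof}

\section{The K\"ulshammer--Puig class, and proofs of Theorems \ref{main-thm}
and \ref{generic-thm}} \label{alpha-section}

Let $C$, $C'$ be as before, and let the $C$-$C'$-bimodule $X$ be a generic
equivalence. Let $\theta:H\to H'$ be the isomorphism given by Proposition
\ref{invariants-Prop} and Lemma \ref{H-Lemma}. Using Proposition \ref{PE-Prop},
we identify $S=S'$ and $E=E'$. Since $P\cong P'$, the spaces $V$ and $V'$ have
the same dimension, which we denote by $m$.

\begin{Lemma} \label{pprime-Lemma}
There is a simple $C'$-module $T$ such that the dimension of $X\ten_{C'}T$ is
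prime to $p$.
\end{Lemma}

\begin{proof}
Let $T_0$ be a simple $C$-module. It is a simple module for a $p'$-group, so
its dimension is prime to $p$. The module $X\ten_{C'}X^*\ten_CT_0$ is the
direct sum of $T_0$ and a module of complexity less than $r$. By Lemma
\ref{cx-Lemma} (iii), its dimension is prime to $p$. Since $X\ten_{C'}-$ is
exact, some composition factor $T$ of $X^*\ten_CT_0$ has the required property.
\end{proof}

Fix such a module $T$, and set
$$d=\dim_k(T),\qquad U=X\ten_{C'}T,\qquad
\CE=\Ext^*_{kP}(U,U)=H^*(P,\End_k(U)).$$
Here $\End_k(U)$ is a $kP$-module through the Hopf algebra structure of Section
\ref{normal-section}. We denote by $\CE^+$ the even part of $\CE$ if $p$ is
odd, and we set $\CE^+=\CE$ if $p=2$. Both $\CE$ and $\CE^+$ are $S$-algebras
with a semilinear action of $E$.

\begin{Lemma} \label{free-Lemma}
With the notation above, the following hold.
\begin{itemize}
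\item[{\rm (i)}] There is an $E$-equivariant surjective $K$-algebra
homomorphism $K\ten_S\CE^+\to K\ten\End_k(T)$ with nilpotent kernel.
\item[{\rm (ii)}] The module $K\ten_S\CE$ is free of rank $d^2$ over the local
ring $K\ten_SH^*(P)=K\ten\Lambda(V)$.
\end{itemize}
\end{Lemma}

\begin{proof}
We have $\CE^E=\Ext^*_C(U,U)$, and $t(\CE^E)$ is the $R$-torsion submodule of
$\CE^E$. Since $P'$ acts trivially on $T$, Proposition \ref{invariants-Prop}
(iii) gives an isomorphism of graded algebras
\begin{equation} \label{Ext-iso}
\CE^E/t(\CE^E)\cong(\Lambda(V')\ten S\ten\End_k(T))^E.
\end{equation}
The right side maps onto $(S\ten\End_k(T))^E$ with nilpotent kernel, and $\fn'$
acts as zero on this quotient. As (\ref{Ext-iso}) is compatible with $\theta$,
the resulting surjection $\CE^E\to(S\ten\End_k(T))^E$ is $R$-linear. If $p$ is
odd, it vanishes in odd degrees. Applying $K\ten_R-$ and (\ref{descent}) yields
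(i).

The rank of a finitely generated graded $R$-module is determined by its Hilbert
series. Thus (\ref{Ext-iso}) and (\ref{descent}) imply that
$$\dim_K(K\ten_S\CE)=2^md^2.$$
The trace $\End_k(U)\to k$ induces a $K\ten\Lambda(V)$-linear map
$\tr:K\ten_S\CE\to K\ten\Lambda(V)$. It satisfies $\tr(ab)=\tr(ba)$ on
$K\ten_S\CE^+$, and $\tr(1)=\dim_k(U)\neq0$. By (i) and the lifting of matrix
units, $K\ten_S\CE^+$ has a unitary subalgebra isomorphic to $M_d(K)$. Let
$a_1,\dots,a_{d^2}$ be a basis of this subalgebra. Modulo the radical of
$K\ten\Lambda(V)$, the restriction of $\tr$ to this subalgebra is a nonzero
symmetric linear form, hence a nonzero multiple of the matrix trace. So the
matrix $(\tr(a_ia_j))$ is invertible over $K\ten\Lambda(V)$. It follows that
the $a_i$ are linearly independent over $K\ten\Lambda(V)$. By comparing
dimensions, they form a basis of $K\ten_S\CE$.
\end{proof}

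\begin{Proposition} \label{alpha-Prop}
We have $\alpha=\alpha'$ in $H^2(E,k^\times)$.
\end{Proposition}

\begin{proof}
The elements $x_i^{q_i/p}$ generate the subalgebra $k\Omega_1(P)$ of $kP$, and
they span an $E$-stable subspace. Let $L=k(t_1,\dots,t_r)$ be the field of
rational functions on this subspace, with the induced action of $E$. Then
$$u=\sum_{i=1}^rt_i\ten x_i^{q_i/p}\in L\ten kP$$
is fixed by $E$. It is primitive and satisfies $u^p=0$, so $L[u]$ is a Hopf
subalgebra of $L\ten kP$. This is the generic cyclic shifted subgroup of
$\Omega_1(P)$.

We use two standard consequences of the identification of rank varieties with
cohomological varieties \cite[\S 5.8]{Ben}. First, if $M$ is a $kP$-module with
$\cx(M)<r$, then $L\ten M$ is projective over $L[u]$. Second, let $\beta$ be
the standard polynomial generator of $\Ext^*_{L[u]}(L,L)$. Restricting to
$L[u]$ and setting $\beta=1$ defines an injective $E$-equivariant algebra
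homomorphism $S\to L$; suitable generators of $S$ are sent to the $t_i^p$, or
to the $t_i$ if they have degree one. We regard $K$ as a subfield of $L$ in
this way.

Let $h$ be the number of Jordan blocks of size less than $p$ of $u$ on
$L\ten U$. We have $h\geq1$, since $\dim_k(U)$ is prime to $p$. We claim that
$h\leq d$. By Lemma \ref{free-Lemma} (ii), there are $d^2$ homogeneous elements
of $\CE$, of degrees $n_j$ say, which form a basis of $K\ten_S\CE$ over
$K\ten\Lambda(V)$. They define a morphism
$$\bigoplus_{j=1}^{d^2}\Omega^{n_j}(k)\to\End_k(U)$$
in the stable category of $kP$. The cohomology of its cone is $S$-torsion, so
the cone has complexity less than $r$. The morphism therefore becomes a stable
isomorphism over $L[u]$. Hence $u$ has exactly $d^2$ Jordan blocks of size less
than $p$ on $\End_L(L\ten U)$. On the other hand it has at least $h^2$ such
blocks, because the tensor product of two blocks of size less than $p$ has
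dimension prime to $p$. This proves the claim.

The $L$-vector space
$$\bar U=\widehat{\Ext}{}^0_{L[u]}(L,L\ten U)=\ker(u)/\mathrm{im}(u^{p-1})$$
has dimension $h$. For $s\in E$, the operator $s\ten\hat s$ on $L\ten U$
commutes with $u$. These operators induce a semilinear projective action of $E$
on $\bar U$, with class $\alpha$. In the same way, $L\ten T$ carries a
semilinear projective action of $E$ with class $\alpha'$.

Restriction to $L[u]$, together with the periodicity given by $\beta$, makes
$\bar U$ a module over $\CE^+$. This yields an $E$-equivariant $L$-algebra
homomorphism
$$L\ten_S\CE^+\to\End_L(\bar U).$$
By Lemma \ref{free-Lemma} (i), the quotient of the left side by its radical is
$\End_L(L\ten T)$. Since $1\leq h\leq d$, the module $\bar U$ is simple of
dimension $d$, and we obtain an $E$-equivariant $L$-algebra isomorphism
$$\End_L(L\ten T)\cong\End_L(\bar U).$$
By the Skolem--Noether theorem, this isomorphism is induced by an $L$-linear
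isomorphism $L\ten T\cong\bar U$. The latter intertwines the two actions of $E$
up to scalars in $L^\times$. Thus $\alpha$ and $\alpha'$ have the same image in
$H^2(E,L^\times)$.

Finally, $L^\times/k^\times$ is the free abelian group on the height one primes
of $k[t_1,\dots,t_r]$. It is a permutation $\mathbb ZE$-module, so
$H^1(E,L^\times/k^\times)=0$. Hence $H^2(E,k^\times)\to H^2(E,L^\times)$ is
injective, and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic-thm}]
Let $(P,E,\alpha)$ and $(P',E',\alpha')$ be the two local triples. By
Proposition \ref{Green-Prop} and Lemma \ref{generic-Lemma}, the two blocks are
generically equivalent if and only if $k_\alpha(P\rtimes E)$ and
$k_{\alpha'}(P'\rtimes E')$ are. If the local triples are isomorphic, then so
are these two algebras. The converse follows from Propositions \ref{PE-Prop}
and \ref{alpha-Prop}, which use the same identification of $E$ with $E'$.
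\end{proof}

\begin{proof}[Proofs of Theorem \ref{main-thm} and Corollary \ref{AR-cor}]
By Theorem \ref{abelian-thm}, the block $B'$ has abelian defect groups. By
Lemma \ref{generic-Lemma}, it is generically equivalent to $B$. Theorem
\ref{generic-thm} shows that the local triples are isomorphic, which proves
Theorem \ref{main-thm}. It follows that
$w(B)=\ell(k_\alpha E)=\ell(k_{\alpha'}E')=w(B')$, and that the two Brauer
correspondents are Morita equivalent. This proves the Corollary.
\end{proof}

\section{Further remarks}

\begin{Remark}
The nilradical of $H$ cannot be dispensed with in Section
\ref{inertial-section}. Let $p=5$ and $P=C_5\times C_5$. The reflection groups
$C_4\times C_4$ and $G(4,2,2)$ in $\mathrm{GL}_2(5)$ both have polynomial rings
of invariants with degrees $4$, $4$. They give isomorphic graded rings $R$, but
they have $16$ and $10$ conjugacy classes, respectively. The function $\lambda$
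distinguishes them. For the first group it takes the value $1$ at two primes,
for the second it takes the value $2$ at three primes, and in both cases it
vanishes elsewhere.
\end{Remark}

\begin{Remark}
Let $\mathcal O$ be a complete discrete valuation ring with residue field $k$.
A stable equivalence of Morita type between blocks over $\mathcal O$ induces
one over $k$, and the source algebra $\mathcal O_\alpha(P\rtimes E)$ of a
Brauer correspondent is determined by the local triple. Thus Theorem
\ref{main-thm} holds over $\mathcal O$ as well.
\end{Remark}

\begin{Remark}
The proofs use that both algebras are blocks, and that one of them has abelian
defect groups. They leave open whether stable equivalences of Morita type
between arbitrary blocks preserve the number of weights. They also give no
information on algebras which are stably equivalent to a block without being
Morita equivalent to one.
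\end{Remark}

\begin{thebibliography}{99}

\bibitem{Alp} J. L. Alperin, {\em Weights for finite groups}, Proc. Sympos.
Pure Math. {\bf 47} (1987), 369--379.

\bibitem{Ben} D. J. Benson, {\em Representations and Cohomology II}, Cambridge
University Press, 1991.

\bibitem{Ben95} D. J. Benson, {\em Cohomology of modules in the principal block
of a finite group}, New York J. Math. {\bf 1} (1995).

\bibitem{BC} D. J. Benson and J. F. Carlson, {\em Nilpotent elements in the
Green ring}, J. Algebra {\bf 104} (1986).

\bibitem{Bes} C. Bessenrodt, {\em The isomorphism type of an abelian defect
group of a block is determined by its modules}, J. London Math. Soc. {\bf 39}
(1989).

\bibitem{CDW} J. F. Carlson, P. W. Donovan and W. W. Wheeler, {\em Complexity
and quotient categories for group algebras}, J. Pure Appl. Algebra {\bf 93}
(1994).

\bibitem{FPS} E. M. Friedlander, J. Pevtsova and A. Suslin, {\em Generic and
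maximal Jordan types}, Invent. Math. {\bf 168} (2007).

\bibitem{GMR} D. Garc\'ia-Lucas, L. Margolis and \'A. del R\'io,
{\em Non-isomorphic $2$-groups with isomorphic modular group algebras},
J. Reine Angew. Math. {\bf 783} (2022).

\bibitem{SGA} A. Grothendieck, {\em Rev\^etements \'etales et groupe
fondamental (SGA 1)}, Lecture Notes in Math. {\bf 224}, Springer, 1971.

\bibitem{KL} R. Kessar and M. Linckelmann, {\em The source permutation module
of a block of a finite group algebra}, arXiv:2507.15125 (2025).

\bibitem{KM} R. Kessar and G. Malle, {\em Quasi-isolated blocks and Brauer's
height zero conjecture}, Ann. of Math. {\bf 178} (2013).

\bibitem{KLZ} S. K\"onig, Y. Liu and G. Zhou, {\em Transfer maps in Hochschild
(co)homology and applications to stable and derived class invariants and the
Auslander--Reiten conjecture}, Trans. Amer. Math. Soc. {\bf 364} (2012).

\bibitem{KP} B. K\"ulshammer and L. Puig, {\em Extensions of nilpotent blocks},
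Invent. Math. {\bf 102} (1990), 17--71.

\bibitem{Li10} M. Linckelmann, {\em Hochschild and block cohomology varieties
are isomorphic}, J. London Math. Soc. {\bf 81} (2010).

\bibitem{LiBook} M. Linckelmann, {\em The Block Theory of Finite Group Algebras
I, II}, Cambridge University Press, 2018.

\bibitem{MNST} G. Malle, G. Navarro, A. A. Schaeffer Fry and P. H. Tiep,
{\em Brauer's height zero conjecture}, Ann. of Math. {\bf 200} (2024).

\bibitem{OAI} OpenAI, {\em The Blockwise Alperin Weight Conjecture}, preprint,
September 2026, github.com/openai/math.

\bibitem{Puig} L. Puig, {\em On the Local Structure of Morita and Rickard
Equivalences between Brauer Blocks}, Progress in Math. {\bf 178},
Birkh\"auser, 1999.

\bibitem{Zhou} Y. Zhou, {\em On the $p'$-extensions of inertial blocks}, Proc.
Amer. Math. Soc. {\bf 144} (2016).

\end{thebibliography}

\end{document}
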